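\documentclass[11pt]{amsart}
\usepackage[centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Or}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}

\title{Simplicity of the Lyapunov spectrum for Anosov flows without bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

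\begin{document}

\begin{abstract}
For $3\le k\le\infty$ we show that an open and dense set of $C^k$ Riemannian metrics with Anosov geodesic flow has simple Lyapunov spectrum for all equilibrium states of H\"older potentials at once. No condition on the curvature is imposed. The same holds, with no bunching hypothesis, for volume-preserving Anosov flows, for transitive Anosov flows, and for H\"older cocycles over subshifts of finite type. The proofs rest on a simplicity criterion for cocycles that need not be fiber-bunched.
\end{abstract}

\maketitle

\section{Introduction}

A repeated Lyapunov exponent is expected to be exceptional among hyperbolic systems, and to disappear under a small perturbation. The purpose of this paper is to confirm this for Anosov flows, and in particular for geodesic flows in negative curvature.

Bonatti and Viana \cite{BV} and Avila and Viana \cite{AV} proved that a cocycle over a shift has simple spectrum (all exponents have multiplicity one) if it satisfies pinching and twisting conditions along a periodic orbit and a homoclinic orbit. These conditions are stated in terms of holonomies, whose existence is ensured by \emph{fiber bunching}: the cocycle must be nearly conformal, compared with the hyperbolicity of the base. Mitsutani \cite{Mit} used this criterion to obtain simple spectrum for an open and dense set of metrics with sectional curvatures $1\le -K<4$, and of $\frac12$-bunched Anosov flows. The related results of Backes, Poletti, Varandas and Lima \cite{BPVL}, DeWitt and Mitsutani \cite{DM}, and Marin, Obata and Poletti \cite{MOP} also assume bunching. Without it, Viana \cite{Vi} showed that typical cocycles have at least two distinct exponents, and conjectured that typically all exponents are distinct.

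We remove the curvature and bunching hypotheses from the three theorems of \cite{Mit}. Throughout, $M$ is a closed connected smooth manifold of dimension at least two.

\begin{theorem}[Geodesic flows]\label{main}
Let $3\le k\le\infty$, and let $\mathcal G^k$ be the space of $C^k$ metrics on $M$ with Anosov geodesic flow. There is a $C^k$-open and $C^k$-dense subset of $\mathcal G^k$ on which the geodesic flow has simple Lyapunov spectrum for the equilibrium state of every H\"older potential. This includes the Liouville measure and the measure of maximal entropy.
\end{theorem}

Negatively curved metrics form an open subset of $\mathcal G^k$, so the conclusion holds among them too. It applies, for instance, to compact quotients of complex hyperbolic space of complex dimension at least two, which carry no strictly $\frac14$-pinched metric \cite{He}.

\begin{theorem}[Conservative flows]\label{volmain}
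Let $2\le k\le\infty$ and let $\omega$ be a smooth volume on $M$. Among the $C^k$ vector fields generating $\omega$-preserving Anosov flows, a $C^k$-open and $C^k$-dense set has simple Lyapunov spectrum for $\omega$, and for the equilibrium state of every H\"older potential.
\end{theorem}

\begin{theorem}[Transitive flows]\label{allmain}
Let $2\le k\le\infty$. Among the $C^k$ vector fields on $M$ generating transitive Anosov flows, a $C^k$-open and $C^k$-dense set has simple Lyapunov spectrum for the equilibrium state of every H\"older potential.
\end{theorem}

The method also gives the open and dense simplicity conjectured by Viana, in the case of equilibrium states on a subshift.

\begin{theorem}[Cocycles]\label{cocmain}
Let $\Sigma$ be an infinite transitive subshift of finite type, $\alpha>0$, and $G=\GL(d,\R)$ or $\SL(d,\R)$. An open and dense set of cocycles in $C^\alpha(\Sigma,G)$ has simple Lyapunov spectrum for the equilibrium state of every H\"older potential.
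\end{theorem}

Openness here refers to the topology of the space under consideration. In its smaller classes, \cite{Mit} states openness in the coarser $C^2$ topology on metrics and $C^1$ topology on vector fields. We do not prove that refinement.

Our starting point is that a cocycle is non-uniformly bunched on each of its Oseledets spaces. This yields measurable holonomies on the quotients of the Lyapunov flag, to which Ledrappier's invariance principle \cite{Led} applies. The construction is known: it rests on Ruelle's work \cite{Ru}, and is used in measure rigidity \cite{EM}, \cite[Appendix B]{BEFR}. From \cite{Vi} we take the idea of carrying the resulting invariance to a periodic orbit, through sets on which the estimates are uniform.

The main difficulty is that finitely many periodic orbits must serve all equilibrium states of all nearby systems. The invariance can be carried to a periodic orbit only if its flags are transverse to the Lyapunov flags of the measure, and no holonomy of the full cocycle is available to arrange this. We treat one pair of consecutive exponents at a time. If some periodic orbit has a small gap between them, a twisting homoclinic loop improves the relative position of the flags (Lemma \ref{improve}). If robustly no periodic orbit does, then transversality cannot fail at that index, because unfolding a tangency would close a gap (Proposition \ref{notangency}).

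\subsection{Outline}
Section \ref{sec:prel} collects background and constructs flags and holonomies. The simplicity criterion is proved in Section \ref{sec:crit}. In Section \ref{sec:pt} we show that it holds on an open and dense subset of any family of cocycles admitting certain local perturbations. Section \ref{sec:geo} constructs these perturbations for geodesic flows, and Section \ref{sec:rest} treats the other classes.

\section{Preliminaries}\label{sec:prel}

\subsection{Lyapunov exponents and product structure}
Let $\sigma:\Sigma\to\Sigma$ be an infinite, transitive, two-sided subshift of finite type, with $\dist(x,y)=\exp(-\min\{|n|:x_n\ne y_n\})$. The \emph{past} and \emph{future} of $x$ are $(x_n)_{n\le0}$ and $(x_n)_{n\ge0}$. The sets $W^u_{loc}(x)$ and $W^s_{loc}(x)$ consist of the points with the same past, respectively future, as $x$; the global sets are $W^u(x)$ and $W^s(x)$. If $x_0=y_0$, then $[x,y]$ has the past of $x$ and the future of $y$.

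Write $\Or(x)$ for the orbit of $x$. For periodic $p,q$ put $\cH(p,q)=W^u(\Or(p))\cap W^s(\Or(q))$. This set contains infinitely many orbits, and its non-periodic points are called \emph{heteroclinic} (also when $p=q$). A \emph{homoclinic point} of $p$ is a point of $W^u(p)\cap W^s(p)$ other than $p$.

A \emph{cocycle} is a map $A:\Sigma\to\GL(d,\R)$ with
\begin{equation}\label{holder}
\|A(x)^{\pm1}\|\le C_0,\qquad \|A(x)-A(y)\|\le C_0\dist(x,y)^\alpha .
\end{equation}
We put $A^n(x)=A(\sigma^{n-1}x)\cdots A(x)$ and $A^{-n}(x)=A^n(\sigma^{-n}x)^{-1}$, and use the same symbols for the action on exterior powers. We fix
\[
\kappa=\alpha/2,\qquad \eps=\alpha/4 .
\]
The letter $C$ denotes constants that may change from line to line.

The exponents of an ergodic measure $\mu$ are $\lambda_1(\mu)\ge\dots\ge\lambda_d(\mu)$, and those of a periodic point are $\lambda_j(p)$. There is a \emph{gap at $j$} if $\lambda_j>\lambda_{j+1}$. The indices $0$ and $d$ always count as gaps, and the conditions imposed below at these two indices are void. The \emph{return matrix} of a point $p$ of period $\ell$ is $A^\ell(p)$. We call $p$ \emph{pinching} if it has a gap at every index. Its eigenlines are then denoted $E_1(p),\dots,E_d(p)$.

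Let $\mu^-$ and $\mu^+$ be the distributions of the past and the future under $\mu$. We say that an ergodic measure $\mu$ has \emph{product structure} if, whenever $\mu(\Omega)=1$, the following holds for $\mu^-\times\mu^+$-almost every $(\xi,\eta)$:
\begin{equation}\label{product}
\text{every point of $\Sigma$ of the form $\xi w\eta$ belongs to $\Omega$.}
\end{equation}
Here $w$ is any finite word and the origin is placed anywhere. Equilibrium states of H\"older potentials have product structure. Indeed, the Gibbs property \cite{Bo75} gives $\mu[uwv]\ge c_w\,\mu[u]\,\mu[v]$ for admissible words $uwv$, with $c_w>0$. So each of the countably many maps $(\xi,\eta)\mapsto\xi w\eta$ pulls back null sets to null sets.

We use three known theorems.

\begin{theorem}[Oseledets--Pesin reduction; see {\cite[Section S.2]{KM}}]\label{reduction}
Let $\mu$ be ergodic and $\tau>0$. On an invariant set of full measure there are measurable maps $\Phi(x)\in\GL(d,\R)$ and $h(x)\ge\|\Phi(x)^{\pm1}\|$, with $h(\sigma^{\pm1}x)\le e^\tau h(x)$, such that $D(x)=\Phi(\sigma x)^{-1}A(x)\Phi(x)$ is block diagonal. There is one block for each distinct exponent $\lambda$, and its singular values lie in $[e^{\lambda-\tau},e^{\lambda+\tau}]$.
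\end{theorem}

\begin{theorem}[Kalinin {\cite[Theorem 1.4]{Kal}}]\label{kalinin}
For every ergodic $\mu$ and $\delta>0$ there is a periodic point $q$ with $|\lambda_j(q)-\lambda_j(\mu)|<\delta$ for all $j$.
\end{theorem}

\begin{theorem}[Ledrappier \cite{Led}; see also \cite{AV10}]\label{ledrappier}
Let $T$ be an invertible ergodic transformation of a Lebesgue probability space, and $\mathcal F$ a $\sigma$-algebra with $T^{-1}\mathcal F\subseteq\mathcal F$ whose iterates generate. Let $B$ be an $\mathcal F$-measurable matrix cocycle with $\log\|B^{\pm1}\|$ integrable and all exponents equal. Then any measurable family of probabilities $\nu_x$ on projective space with $B(x)_*\nu_x=\nu_{Tx}$ is $\mathcal F$-measurable modulo null sets.
\end{theorem}

We also use the cone criterion for dominated splittings \cite[Appendix B]{BDV}. A dominated splitting with given dimensions is unique. If it is defined over a compact invariant set, it extends continuously to the maximal invariant set of a neighborhood. For a bi-infinite sequence of matrices in a compact subset of $\GL(d,\R)$, it persists under uniformly small perturbations, with nearly the same rate.

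\subsection{Flags and holonomies}
For $B\in\GL(d,\R)$ and a subspace $S$, let $\bar B:\R^d/S\to\R^d/BS$ be the induced map, and put $\Delta(B,S)=\|B|_S\|\,\|\bar B^{-1}\|$. This is the norm of the derivative at $BS$ of the action of $B^{-1}$ on the Grassmannian.

\begin{definition}
The \emph{forward $j$-block} with constants $C,\gamma>0$ is the set of $x$ for which some subspace $S$ of codimension $j$ satisfies
\begin{equation}\label{block}
\Delta\big(A^k(\sigma^nx),A^n(x)S\big)\le Ce^{\eps n-\gamma k}\qquad\text{for all }n,k\ge0.
\end{equation}
A point is \emph{forward $j$-regular} if it lies in some such block.
\end{definition}

Condition \eqref{block} implies
\begin{equation}\label{slow}
|A^n(x)v|/|A^n(x)w|\to0\qquad\text{for all }v\in S,\ w\notin S.
\end{equation}
Any two subspaces satisfying \eqref{slow} are nested. So $S$ is unique; we call it $F_j(x)$, and these spaces decrease with $j$. Since \eqref{block} is a closed condition on $(x,S)$, \emph{blocks are compact and $F_j$ is continuous on each block}. A finite union of blocks, or the image of a block under $\sigma^{\pm1}$, is contained in a block, and $A(x)F_j(x)=F_j(\sigma x)$.

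Reversing time and using subspaces of dimension $j$, we get backward $j$-blocks and spaces $G_j(x)$, which increase with $j$. Every statement below has a time-reversed version, which we use freely. A point is \emph{$j$-transverse} if it is forward and backward $j$-regular and $G_j(x)\oplus F_j(x)=\R^d$. A periodic point with a gap at $j$ is $j$-transverse, and $G_j,F_j$ are sums of generalized eigenspaces. By Theorem \ref{reduction}, if $\mu$ has a gap at $j$, then almost every point is $j$-transverse, and $G_j,F_j$ are sums of Oseledets spaces.

\begin{lemma}\label{flags}
For each forward $j$-block $\cB$ there are a forward $j$-block $\cB'$ and a constant $C$ such that, if $x\in\cB$ and $y\in W^s_{loc}(x)$, then $y\in\cB'$ and
\[
\dist\big(F_j(\sigma^nx),F_j(\sigma^ny)\big)\le C\dist(\sigma^nx,\sigma^ny)^\kappa\qquad(n\ge0).
\]
\end{lemma}

\begin{proof}
Assume $y\neq x$ and let $\rho_n=\dist(\sigma^nx,\sigma^ny)=e^{-n}\rho_0$. Near $S_n=F_j(\sigma^nx)$ use the graph chart $\Hom(S_n,S_n^\perp)$. When $\rho_n$ is small, $A(\sigma^ny)^{-1}$ maps a fixed ball in chart $n+1$ into chart $n$ by $v\mapsto T_nv+R_n(v)$. Here $T_n$ is the derivative at $0$ of the action of $A(\sigma^nx)^{-1}$, and
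\[
|R_n(0)|\le C\rho_n^\alpha,\qquad \|DR_n(v)\|\le C(\rho_n^\alpha+|v|).
\]
By \eqref{block}, the product $T_{n,k}=T_n\cdots T_{n+k-1}$ has norm at most $Ce^{\eps n-\gamma k}\le C\rho_n^{-\eps}e^{-\gamma k}$. On sequences $(v_n)_{n\ge n_0}$ with $\sup_n\rho_n^{-\kappa}|v_n|\le1$ define
\[
(\Gamma v)_n=\sum_{k\ge0}T_{n,k}R_{n+k}(v_{n+k+1}).
\]
Then $|(\Gamma v)_n|\le C\rho_n^{\kappa+\eps}$, and $\Gamma$ has Lipschitz constant at most $C\rho_{n_0}^{\eps}$ in this weighted norm. Let $n_0\ge0$ be the first time at which $\rho_{n_0}$ is below a suitably small constant. Then $n_0$ is uniformly bounded and $\Gamma$ has a fixed point. It defines subspaces $S'_n$ with $A(\sigma^ny)S'_n=S'_{n+1}$ and $\dist(S_n,S'_n)\le C\rho_n^\kappa$.

It remains to check \eqref{block} for these subspaces. The derivatives $T'_n=T_n+DR_n(v_{n+1})$ satisfy $\|T'_n-T_n\|\le Ce^{-\kappa n}$, and
\[
T'_{n,k}=T_{n,k}+\sum_{l=0}^{k-1}T'_{n,l}\,(T'_{n+l}-T_{n+l})\,T_{n+l+1,k-l-1}.
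\]
So $u_k=e^{\gamma k}\|T'_{n,k}\|$ satisfies $u_k\le Ce^{\eps n}+C\sum_{l<k}e^{-\eps(n+l)}u_l$. Gronwall's inequality gives $u_k\le Ce^{\eps n}$. Pulling back through the first $n_0$ steps only changes the constants.
\end{proof}

An \emph{interval} is a set $I=\{a+1,\dots,b\}\subseteq\{1,\dots,d\}$ with at least two elements. The letters $a,b$ always refer to $I$ in this way. Where defined, let $Q^+=F_a/F_b$ and $Q^-=G_b/G_a$, and let $A_Q$ be the induced cocycle. We identify $Q^+$ with $F_a\cap F_b^\perp$. A \emph{forward $I$-block} is the set of points, in given forward $a$- and $b$-blocks, at which
\begin{equation}\label{bunch}
\|A_Q^n(x)\|\,\|A_Q^n(x)^{-1}\|\le Ce^{\eps n}\qquad(n\ge0)
\end{equation}
on $Q^+$. Backward $I$-blocks are defined using $Q^-$. At a point that is transverse at $a$ and $b$ we have $\R^d=G_a\oplus E_I\oplus F_b$, where $E_I=G_b\cap F_a$. There we identify both $Q^+$ and $Q^-$ with $E_I$.

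\begin{lemma}\label{holonomy}
Let $\cB$ be a forward $I$-block. The local stable sets of its points lie in a single forward $I$-block. For $x\in\cB$ and $y\in W^s_{loc}(x)$, let $\Pi_n:Q^+(\sigma^nx)\to Q^+(\sigma^ny)$ be the orthogonal projection. Then
\[
H^s_{x,y}=\lim_{n\to\infty}A_Q^n(y)^{-1}\,\Pi_n\,A_Q^n(x)
\]
exists, is invertible, and is continuous in $(x,y)$. Moreover $H^s_{x,x}=\id$, $H^s_{y,z}H^s_{x,y}=H^s_{x,z}$ and $H^s_{\sigma x,\sigma y}A_Q(x)=A_Q(y)H^s_{x,y}$.
\end{lemma}

\begin{proof}
Call the $n$-th term $H_n$. By Lemma \ref{flags} and \eqref{bunch}, for $n$ beyond a uniform bound,
\[
H_n^{-1}H_{n+1}=A^n_Q(x)^{-1}\big(\id+O(e^{-\kappa n})\big)A_Q^n(x)=\id+O(e^{-\eps n}).
\]
So $H_n$ and $H_n^{-1}$ converge uniformly. The identity $A_Q^n(y)=\Pi_nA_Q^n(x)H_n^{-1}$ gives \eqref{bunch} at $y$. The projections for three points compose correctly up to $O(e^{-\kappa n})$, so the same estimate gives the composition rule. The other two identities are immediate.
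\end{proof}

The same formula defines $H^s_{x,y}$ for all $y\in W^s(x)$, and time reversal gives $H^u$ on $Q^-$. A linear map $B$ is $\|B\|\|B^{-1}\|$-Lipschitz on projective space, and $\eps<\kappa$. Hence, for lines $U\subset Q^+(x)$ and $V\subset Q^+(y)$,
\begin{equation}\label{lines}
\dist\big(A^n_Q(x)U,A_Q^n(y)V\big)=O(e^{-\kappa n})\text{ along a subsequence}\ \Longrightarrow\ H^s_{x,y}U=V.
\end{equation}

A periodic point $p$ is \emph{$I$-bunched} if $\lambda_{a+1}(p)-\lambda_b(p)<\eps$. If it also has gaps at $a$ and $b$, it lies in a forward and a backward $I$-block. For a homoclinic point $z$ that is transverse at $a$ and $b$ we then have the \emph{loop}
\[
\psi^I_{p,z}=H^s_{z,p}\circ H^u_{p,z}\in\GL(E_I(p)).
\]

\begin{remark}\label{continuity}
The constants in Lemmas \ref{flags} and \ref{holonomy} depend only on $C_0$, $\alpha$ and the constants of the block. Also, \eqref{block} is closed under uniform convergence of cocycles, and the block constants of a periodic point can be chosen locally independent of $A$. So, among cocycles satisfying \eqref{holder}, the flags at a given heteroclinic point and the loops $\psi^I_{p,z}$ depend continuously on $A$ in the uniform norm.
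\end{remark}

\subsection{Orbits near a periodic point}
Say that a compact set $Z$ with $\sigma^{-1}Z\subseteq Z$ is \emph{concentrated at} a periodic point $p$ if, for each neighborhood of $\Or(p)$, the backward orbits in $Z$ spend a uniformly bounded number of steps outside it. Suppose that $c_k$ is a sequence of positive continuous functions on $Z$, submultiplicative over $\sigma^{-1}$, whose exponential growth rate at $p$ is less than $\chi$. Then
\begin{equation}\label{uniform}
c_k\le Ce^{\chi k}\quad\text{on }Z.
\end{equation}
To see this, choose $k_0$ with $c_{k_0}<e^{\chi k_0}$ near $\Or(p)$, and cut orbits into pieces of length $k_0$.

\begin{lemma}\label{attraction}
Let $Z$ be concentrated at $p$, and let $W'\subset W$ be continuous, backward invariant subbundles of $Z\times\Lambda^r\R^d$. Assume that every exponent of $A$ at $p$ on $W'$ exceeds every exponent on $W/W'$. Call a family of complements of $W'$ in $W$ \emph{bounded} if their angles with $W'$ are bounded away from zero.
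\begin{enumerate}
\item Over a full orbit in $Z$ there is at most one bounded invariant family.
\item Let $(S_n)$ be a bounded family at points $x_n\in Z$, and suppose $k_n\to\infty$ and $\sigma^{-k_n}x_n\to x$. Then the orbit of $x$ carries a bounded invariant family, and $A^{-k_n}(x_n)S_n$ converges to its value at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Using the orthogonal complement as origin, identify complements with elements of $\Hom(W/W',W')$. The map $A^{-k}$ acts affinely, and by \eqref{uniform} its linear part has norm at most $Ce^{-\gamma k}$ for some $\gamma>0$. This proves (1). The translation parts for $k=1$ are bounded, so by summing a geometric series all backward iterates of the $S_n$ form a bounded family. Hence any accumulation point of $A^{-k_n}(x_n)S_n$ has a bounded full orbit, and (2) follows from (1).
\end{proof}

\begin{lemma}\label{inclination}
Let $p$ be periodic with a gap at $j$.
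\begin{enumerate}
\item If $y\in W^u(p)$ is $j$-transverse, then $Z=\Or(p)\cup\{\sigma^{-n}y:n\ge0\}$ lies in one forward $j$-block. If these hypotheses hold for $j=a,b$, and moreover $p$ is $I$-bunched and $y$ lies in a forward $I$-block, then $Z$ lies in one forward $I$-block.
\item Let $y'\in W^s(p)$ be $j$-transverse and let $y\in W^u_{loc}(p)$. For large multiples $N$ of the period put $y_N=[\sigma^Ny',y]$. Then $G_j(y_N)\to G_j(y)$, and $F_l(y_N)\to F_l(y)$ whenever $y$ is forward $l$-regular.
\item Let $K$ be a finite union of periodic orbits with a gap at $j$ and of $j$-transverse heteroclinic orbits between them. Then $G_j\oplus F_j$ is a dominated splitting over $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{flags}, $G_j$ is continuous on $Z$. Lemma \ref{attraction}, with $W'=G_j$ and $W=\R^d$, shows that $F_j$ is continuous on $Z$ too. By \eqref{uniform}, on any orbit segment of length $k$ in $Z$ the left side of \eqref{block} is at most $Ce^{-\gamma k}$, and that of \eqref{bunch} is at most $Ce^{\eps k}$. Both quantities are submultiplicative. So it suffices to cut an arbitrary segment at $y$ and use the regularity of $y$.

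(2) By the reversed form of (1) and Lemma \ref{flags}, the $y_N$ lie in one backward $j$-block. They lie in $W^s_{loc}(y)$, hence in one forward $l$-block. Finally, $y_N\to y$.

(3) Both bundles are continuous on $K$ by (1) and Lemma \ref{flags}. Orbits in $K$ spend bounded time away from the periodic orbits, so domination follows as in \eqref{uniform}.
\end{proof}

\section{A simplicity criterion}\label{sec:crit}

\begin{definition}\label{typical}
A cocycle is \emph{weakly typical} if there is a finite, possibly empty, set $\cP$ of pinching periodic points such that
\begin{enumerate}
\item[(R)] for all $p,p'\in\cP$, some point of $\cH(p,p')$ is transverse at every index,
\end{enumerate}
and such that each interval $I$ is either twisted or wide, in the following sense.
\begin{enumerate}
\item[(T)] $I$ is \emph{twisted} if some $I$-bunched $p\in\cP$ has a homoclinic point $z$, transverse at every index, with $\psi^I_{p,z}E_l(p)\ne E_r(p)$ for all $l,r\in I$.
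\item[(W)] $I$ is \emph{wide} if no periodic point is $I$-bunched and, in case $I=\{i,i+1\}$, every heteroclinic point is $i$-transverse.
\end{enumerate}
\end{definition}

The definition is symmetric under time reversal.

\begin{theorem}\label{criterion}
A weakly typical cocycle has simple Lyapunov spectrum for every ergodic measure with product structure.
\end{theorem}

\subsection{Transverse connections}
The main step is to connect $\cP$ to an arbitrary periodic orbit.

\begin{proposition}\label{connect}
Let $A$ be weakly typical, let $p\in\cP$, and let $q$ be any periodic point. Then each of $\cH(p,q)$ and $\cH(q,p)$ contains a point that is transverse at all gaps of $q$.
\end{proposition}

A point $y$ in the unstable set of a pinching point has a complete flag $G_1(y)\subset\dots\subset G_d(y)$. If $y$ is forward $j$-regular, the \emph{position} of $F_j(y)$ is
\[
J_j(y)=\big\{l:\ F_j(y)\cap G_l(y)\ne F_j(y)\cap G_{l-1}(y)\big\}.
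\]
It has $d-j$ elements, and equals $\{j+1,\dots,d\}$ exactly when $y$ is $j$-transverse. Otherwise there is $i<d$ with $i\in J_j(y)$ and $i+1\notin J_j(y)$. The next lemma says that a twisting loop changes such a position.

\begin{lemma}\label{improve}
Let $I=\{i,i+1\}$ and let $p,z$ be as in \textup{(T)}. Let $y\in W^u_{loc}(p)$ be forward $j$-regular, and suppose that $J=J_j(y)$ contains $i$ but not $i+1$. Put $y_N=[\sigma^Nz,y]$. Then $J_j(y_N)\ne J$ for infinitely many multiples $N$ of the period $\ell$ of $p$.
\end{lemma}

\begin{proof}
Suppose that $J_j(y_N)=J$ for all large $N$, and consider only these $N$. We will show that the loop fixes $E_i(p)$, contrary to (T).

On $K=\Or(p)\cup\Or(z)$ the lines $E_l=G_l\cap F_{l-1}$ form a continuous invariant splitting, by Lemma \ref{inclination}(3). Let $e_l(x)$ be a unit vector in $E_l(x)$. For any basis $(g_l)$ of $\R^d$, let $(g_L)$ be the associated basis of $\Lambda^{d-j}\R^d$, indexed by sets $L$ of $d-j$ indices, and let $(g_L^*)$ be its dual basis. Write $L\le J$ if, for every $r$, the $r$-th smallest element of $L$ is at most that of $J$. Put $J'=(J\setminus\{i\})\cup\{i+1\}$, so that $J'\not\le J$.

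\smallskip
\emph{Step 1: backward iterates of $F_j(y_N)$.}
Let $Z$ be the closure of the union of the backward orbits of the $y_N$. It contains $y$ and $K$, and it is concentrated at $p$. Each of its points is in the local unstable set of a point of $K$. By Lemmas \ref{flags} and \ref{inclination}(1), $Z$ lies in one backward block at each index, so the flag $G$ is continuous on $Z$.

For $x\in Z$ take a basis $(g_l)$ with $G_l(x)=\langle g_1,\dots,g_l\rangle$ for all $l$, and set
\[
W(x)=\langle g_L:L\le J\rangle,\qquad W'(x)=\langle g_L:L\le J,\ L\ne J\rangle .
\]
A triangular change of basis preserves these spaces, so they form continuous invariant bundles. They satisfy the hypothesis of Lemma \ref{attraction}, because $\sum_{l\in L}\lambda_l(p)>\sum_{l\in J}\lambda_l(p)$ when $L\le J$ and $L\ne J$.

A subspace in position $J$ has a basis with one vector in $G_l\setminus G_{l-1}$ for each $l\in J$. So its top exterior power is a complement of $W'$ in $W$. Let $f^N$ be a unit vector in $\Lambda^{d-j}F_j(y_N)$, and put $f^N_k=A^{-k}(y_N)f^N$. The lines $\R f^N$ converge to $\Lambda^{d-j}F_j(y)$, which is also a complement, so they form a bounded family. Over $K$ the lines $\R e_J$ form a bounded invariant family. By Lemma \ref{attraction},
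\begin{equation}\label{flimit}
\R f^N_k\to\R e_J(x)\qquad\text{whenever }k\to\infty\text{ and }\sigma^{-k}y_N\to x\in K.
\end{equation}

\smallskip
\emph{Step 2: the $J'$ coordinate is small.}
Fix a basis $(g_l)$ adapted to the flag at $y$ as above, and put $\phi_k=g_{J'}^*\circ A^k(\sigma^{-k}y)$. Apply Lemma \ref{attraction} to the complements $\langle g_{l+1},\dots,g_d\rangle$ of $G_l(y)$. It shows that the line $A^{-k}(y)\R g_l$ is asymptotic to $E_l(\sigma^{-k}p)$ for each $l$. Hence $\R\phi_k$ is asymptotic to $\R e^*_{J'}(\sigma^{-k}p)$.

Let $s_k=|\phi_k|\,|f_k^N|$. By the last statement and \eqref{flimit}, if $k$ and $N-k$ are both large, then $s_{k+\ell}/s_k$ is close to $\exp\big(\ell(\lambda_{i+1}(p)-\lambda_i(p))\big)$. This number exceeds $e^{-\eps\ell}$ because $p$ is $I$-bunched. Therefore, with $C$ independent of $N$,
\begin{equation}\label{sk}
s_n\le Ce^{\eps(k-n)}s_k\qquad(0\le n\le k\le N).
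\end{equation}

For $0\le n\le N$ we have $\dist(\sigma^{-n}y,\sigma^{-n}y_N)\le Ce^{-(N-n)}$. Since
\[
\phi_{n+1}(f^N_{n+1})=\phi_n\big(A(\sigma^{-n-1}y)A(\sigma^{-n-1}y_N)^{-1}f_n^N\big),
\]
it follows that
\[
|\phi_{n+1}(f^N_{n+1})-\phi_n(f^N_n)|\le Ce^{-\alpha(N-n)}s_n .
\]
The functional $\phi_0$ vanishes on $W(y)$, which contains $\Lambda^{d-j}F_j(y)$. So Lemma \ref{flags} gives $|\phi_0(f^N)|\le Ce^{-\kappa N}s_0$. Summing, and using \eqref{sk} and $\eps<\kappa$, we obtain
\[
\frac{|\phi_k(f^N_k)|}{s_k}\le C\sum_{n=0}^ke^{-\kappa(N-n)}e^{\eps(k-n)}\le Ce^{-\kappa(N-k)}\qquad(0\le k\le N).
\]
Fix a positive multiple $m$ of $\ell$, take $k=N-m$, and let $N\to\infty$. Then $\sigma^{-k}y_N\to\sigma^mz$, so \eqref{flimit} yields
\begin{equation}\label{minor}
\big|e^*_{J'}(p)\big(e_J(\sigma^mz)\big)\big|\le Ce^{-\kappa m}.
\end{equation}

\smallskip
\emph{Step 3: the loop.}
Write $e_l(\sigma^mz)=\sum_rc_{rl}\,e_r(p)$. Then $|c_{ll}|\to1$ as $m\to\infty$. Since $e_l(\sigma^mz)\in F_{l-1}(\sigma^mz)$, Lemma \ref{flags} gives $c_{rl}=O(e^{-\kappa m})$ for $r<l$. The quantity in \eqref{minor} is the minor of $(c_{rl})$ with rows $J'$ and columns $J$. That submatrix is lower triangular up to $O(e^{-\kappa m})$, so the minor equals
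\[
c_{i+1,i}\prod_{l\in J\setminus\{i\}}c_{ll}+O(e^{-\kappa m}).
\]
Thus $c_{i+1,i}=O(e^{-\kappa m})$. It follows that the lines defined by $E_i(\sigma^mz)$ and $E_i(p)$ in $Q^+=F_{i-1}/F_{i+1}$ are $O(e^{-\kappa m})$ apart. By \eqref{lines}, $H^s_{z,p}E_i(z)=E_i(p)$.

In $Q^-=G_{i+1}/G_{i-1}$ the line $E_i$ is $G_i/G_{i-1}$. The reversed forms of Lemma \ref{flags} and \eqref{lines} therefore give $H^u_{p,z}E_i(p)=E_i(z)$. So $\psi^I_{p,z}$ fixes $E_i(p)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{connect}]
By symmetry it is enough to treat $\cH(p,q)$. To a point $y\in\bigcup_{p'\in\cP}\cH(p',q)$ attach the table of numbers $\dim(G_l(y)\cap F_j(y))$, where $1\le l\le d$ and $j$ is a gap of $q$. The table is constant along orbits. Choose $y$ minimizing the sum of its entries.

The entries are upper semicontinuous functions of the subspaces. So, after moving $y$ along its orbit into a local unstable set, the points $y_N$ of Lemma \ref{inclination}(2) have the same table as $y$ for large $N$, whenever $y'$ connects two orbits of $\cP$ and is transverse at every index. By (R), this table therefore occurs in $\cH(p',q)$ for \emph{every} $p'\in\cP$.

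It remains to show that $y$ is transverse at each gap $j$ of $q$. If not, pick $i<d$ with $i\in J_j(y)$ and $i+1\notin J_j(y)$. If $\{i,i+1\}$ is twisted, we may take $y$ in the local unstable set of the periodic point given by (T). Then Lemma \ref{improve} contradicts the previous paragraph.

If $\{i,i+1\}$ is wide, then $q$ has a gap at $i$ and $G_i(y)\oplus F_i(y)=\R^d$. When $i\le j$ we get $F_j\cap G_i\subseteq F_i\cap G_i=0$, so $i\notin J_j(y)$. When $i>j$ we get $F_j+G_i=\R^d$, so $i+1\in J_j(y)$. Both are contradictions.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}
Let $\mu$ be ergodic with product structure, and suppose that it has a repeated exponent. Let $I=\{a+1,\dots,b\}$ be the set of all indices of that exponent. By Theorem \ref{reduction}, almost every point is transverse at $a$ and $b$ and lies in forward and backward $I$-blocks, and $E_I$ is the Oseledets space. By the Krylov--Bogolyubov argument there is a measurable family of probabilities $\nu_x$ on $\mathbb PE_I(x)$ with $A(x)_*\nu_x=\nu_{\sigma x}$.

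\begin{lemma}\label{invariance}
There is an invariant set $\Omega$ of full measure, on which all the above holds, such that $(H^*_{x,y})_*\nu_x=\nu_y$ whenever $x,y\in\Omega$, $y\in W^*(x)$ and $*\in\{s,u\}$.
\end{lemma}

\begin{proof}
Let $Y$ be the union of the local stable sets through a forward $I$-block of positive measure. Let $T=\sigma^{r}$ be the first return map to $Y$. Membership in $Y$ depends only on the future, and hence so does $r$. Thus the $\sigma$-algebra of futures on $Y$ satisfies the hypotheses of Theorem \ref{ledrappier}. Fix one past ending in each symbol, and let $\bar x\in W^s_{loc}(x)$ be the point with that past. The cocycle
\[
B(x)=H^s_{Tx,\overline{Tx}}\,A_Q^{r(x)}(x)\,H^s_{\bar x,x}=H^s_{T\bar x,\overline{Tx}}\,A_Q^{r(x)}(\bar x),
\]
written in measurable orthonormal frames of the spaces $Q^+(\bar x)$, depends only on the future. The local holonomies are uniformly bounded on $Y$ by Lemma \ref{holonomy}. So all exponents of $B$ are equal, and $\log\|B^{\pm1}\|=O(r)$ is integrable by Kac's formula. By Theorem \ref{ledrappier}, $(H^s_{x,\bar x})_*\nu_x$ depends only on the future, outside a null set.

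Countably many sets $Y$ cover almost all of $\Sigma$. Argue likewise for $H^u$, and remove all iterates of the exceptional null sets.
\end{proof}

Next we attach a periodic point to $\mu$, by a linear version of Katok's closing argument \cite{Kat}.

\begin{lemma}\label{katok}
There are a periodic point $q$ with gaps at $a$ and $b$, and a compact set $P\subseteq\Omega$ of positive measure, such that $[q,x]$ and $[x,q]$ are defined and transverse at $a$ and $b$ for all $x\in P$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{reduction} with $\tau$ much smaller than $\alpha$ and than the differences between distinct exponents. Fix $h_0$ with $\mu\{h\le h_0\}>0$. Given a small $\delta>0$, choose a compact $P\subseteq\Omega\cap\{h\le h_0\}$ of positive measure such that $P$ and $\Phi(P)$ have diameter at most $\delta$. By recurrence there are $u\in P$ and $n\ge1$ with $\sigma^nu\in P$. Let $q$ be the periodic point repeating $u_0\dots u_{n-1}$.

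Let $x\in P$ and $y=[q,x]$. Put $v_k=\sigma^kx$ and $t_k=k$ for $k\ge0$. Put $v_k=\sigma^{k\bmod n}u$ and $t_k=\dist(k,n\Z)$ for $k<0$. Then $\dist(\sigma^ky,v_k)\le\delta e^{-t_k}$ and $h(v_k)\le h_0e^{\tau t_k}$. Moreover, either $v_{k+1}=\sigma v_k$ or both points lie in $P$. Hence
\[
\sup_{k\in\Z}\big\|\Phi(v_{k+1})^{-1}A(\sigma^ky)\Phi(v_k)-D(v_k)\big\|\le C(\delta^\alpha+\delta),
\]
with $C$ independent of $\delta$ and $x$.

Let $j\in\{a,b\}$ with $0<j<d$. For small $\delta$, the cone criterion gives this sequence of matrices a dominated splitting $U_k\oplus S_k$ with $\dim U_k=j$ and rate at least $\frac12(\lambda_j(\mu)-\lambda_{j+1}(\mu))$. Since $\|\Phi(v_k)^{\pm1}\|\le h_0e^{\tau|k|}$, the space $\Phi(x)S_0$ satisfies \eqref{slow} at $y$, and $\Phi(x)U_0$ satisfies its reversed form.

The same estimate along the orbit of $q$, with $v_k=\sigma^{k\bmod n}u$ for all $k$, gives a dominated splitting which is periodic by uniqueness. So $q$ has a gap at $j$. By Lemma \ref{flags}, $y$ is forward and backward $j$-regular. The complementary spaces just found must then be $F_j(y)$ and $G_j(y)$. The point $[x,q]$ is treated symmetrically.
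\end{proof}

We can now finish the proof. By Theorem \ref{kalinin} the interval $I$ is not wide, so it is twisted. Let $p,z$ be as in (T), and let $\ell$ be the period of $p$. By product structure we can choose $x',x''\in P$ such that the past $\xi$ of $x'$ and the future $\eta$ of $x''$ satisfy \eqref{product}.

Proposition \ref{connect} gives $y'\in W^u(\Or(p))\cap W^s(q)$ transverse at $a$ and $b$. Join it to $[q,x'']$ by Lemma \ref{inclination}(2), and shift. We obtain $y^+\in W^u_{loc}(p)$ which ends with $\eta$ and is transverse at $a$ and $b$. It lies in a forward $I$-block because $x''$ does. Symmetrically we obtain $y^-\in W^s_{loc}(p)$ which begins with $\xi$, is transverse at $a$ and $b$, and lies in a backward $I$-block.

For positive multiples $N,N'$ of $\ell$ put $x_{N,N'}=[\sigma^Ny^-,\sigma^{-N'}y^+]$. For large $N$, let $z_N$ be obtained from $x_{N,N}$ by replacing its coordinates in $[-N,N]$ with those of $z$. All these points have the form $\xi w\eta$, so they belong to $\Omega$. By Lemmas \ref{inclination}(1) and \ref{holonomy}, they lie in one forward and one backward $I$-block. As $N,N'\to\infty$ we have $x_{N,N'}\to p$ and $z_N\to z$, so the spaces $E_I$ and the holonomies converge as well. Pass to a subsequence along which $\nu_{x_{N,N}}$ tends to a probability $\nu$ on $\mathbb PE_I(p)$.

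The point $x_{N,N+\ell}$ has the same past as $x_{N,N}$, and $\sigma^\ell x_{N,N+\ell}=x_{N+\ell,N}$ has the same future. The corresponding holonomies tend to the identity. So Lemma \ref{invariance} gives $A^\ell(p)_*\nu=\nu$.

The points $z_N$ and $x_{N,N}$ differ only in a window independent of $N$. So the map $H^s_{z_N,x_{N,N}}H^u_{x_{N,N},z_N}$ preserves $\nu_{x_{N,N}}$ and tends to $\psi^I_{p,z}$. Hence $(\psi^I_{p,z})_*\nu=\nu$.

Since $p$ is pinching, Poincar\'e recurrence for $A^\ell(p)$ shows that $\nu$ is carried by the eigenlines $E_l(p)$, $l\in I$. The loop must then send one of them to an eigenline. This contradicts (T) and proves Theorem \ref{criterion}. \qed

\section{Pinching and twisting in families}\label{sec:pt}

We now isolate the perturbations that are needed. Below, $L$ and $L'$ range over a neighborhood of the identity in $\SL(d,\R)$.

\begin{definition}\label{flexible}
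Let $\cU$ be a topological space and $X\mapsto A_X$ a family of cocycles on $\Sigma$, continuous in the uniform norm and satisfying \eqref{holder} with fixed $C_0,\alpha$. The family is \emph{flexible} if the following hold for every $X\in\cU$.
\begin{enumerate}
\item[(F1)] For each periodic $q$ there are a matrix $B$, an integer $m\ge1$, and a continuous map $L\mapsto X_L$ with $X_\id=X$, such that the return matrix of $q$ for $X_L$ is conjugate to $(BL)^m$.
\item[(F2)] For each heteroclinic $y$, and each heteroclinic $y'$ outside a finite set of orbits depending on $X$ and $y$, there is a continuous map $(L,L')\mapsto X_{L,L'}$ with $X_{\id,\id}=X$. Its cocycle equals $A_X(y)L$ at $y$, equals $A_X(y')L'$ at $y'$, and equals $A_X$ at all other points of $\overline{\Or(y)}\cup\overline{\Or(y')}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{generic}
In a flexible family, $A_X$ is weakly typical for all $X$ in an open and dense subset of $\cU$.
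\end{theorem}

\subsection{Twisting}\label{ssec:twist}
The perturbation in (F2) leaves $G_j(y)$ unchanged and replaces $F_j(y)$ by $L^{-1}F_j(y)$. So an arbitrarily small perturbation makes a heteroclinic point of $\cH(p,q)$ transverse at all common gaps of $p$ and $q$.

Suppose next that $z$ is a homoclinic point of $p$, transverse at all gaps of $p$. Let $p$ be $I$-bunched with gaps at $a$ and $b$. Apply (F2) at $z$, with $L$ preserving $E_I(z)$ and equal to the identity on $G_a(z)\oplus F_b(z)$. The loop becomes
\begin{equation}\label{newloop}
H^s_{z,p}\circ L|_{E_I(z)}\circ H^u_{p,z},
\end{equation}
and the loops of intervals disjoint from $I$ do not change. The factor $L|_{E_I(z)}$ is any element of $\SL(E_I(z))$ near the identity. If $p$ is pinching, a generic choice gives the condition in (T). By Remark \ref{continuity}, this condition is open in $X$, and so is the transversality of a given heteroclinic point.

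\subsection{Pinching}
As in \cite{BV} and \cite{Mit}, complex eigenvalues are removed by passing to periodic orbits near a homoclinic orbit. We also need to control the exponents. We use Kronecker's theorem in place of rotation numbers.

\begin{proposition}\label{pinching}
Let $X\in\cU$, let $q$ be periodic and let $\delta>0$. There are parameters arbitrarily close to $X$ having a pinching periodic point whose exponents are within $\delta$ of those of $q$ for $X$.
\end{proposition}

\begin{proof}
Call a matrix \emph{nonresonant} if its eigenvalues are simple, have distinct moduli apart from conjugate pairs, and the arguments of those in the upper half-plane are rationally independent together with $\pi$. Such matrices are dense, as one sees from the real Jordan form. The property is preserved by powers and by positive scalars. So by (F1) we may assume that the return matrix of $q$ is nonresonant.

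Then $\R^d$ splits at $q$ into eigenlines and planes $E_I(q)$, where $I$ runs over the conjugate pairs. Give each plane an inner product for which the return matrix is a multiple of a rotation. Take a homoclinic point $z$ of $q$. By Section \ref{ssec:twist}, without changing the cocycle on $\Or(q)$, we may assume that $z$ is transverse at all gaps of $q$ and that each loop $\psi_I=\psi^I_{q,z}$ has two distinct singular values.

By Lemma \ref{inclination}(3), the splitting into lines and planes is dominated over $K=\Or(q)\cup\Or(z)$. It extends to the maximal invariant set $\Lambda$ of a small closed neighborhood of $K$. Fix $\delta'<\frac12\min(\delta,\eps)$. As in \eqref{uniform}, there is $n_0$ such that over $K$ the singular values of $A^{n_0}$ on each summand lie strictly between $e^{n_0(\lambda-\delta')}$ and $e^{n_0(\lambda+\delta')}$, where $\lambda$ is the corresponding exponent of $q$. Shrinking the neighborhood, the same holds over $\Lambda$. So all periodic points of $\Lambda$ have exponents within $\delta'$ of those of $q$, and $\Lambda$ lies in a forward and a backward $I$-block for each pair $I$.

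For a large multiple $N$ of the period of $q$, let $q_N$ be the $2N$-periodic point that agrees with $z$ on $[-N,N]$, and let $u=[q_N,z]$. Both lie in $\Lambda$. On $E_I$, equivariance of the holonomies gives
\[
A^N(q_N)=\big(H^u_{\sigma^Nu,\sigma^Nq_N}H^s_{q,\sigma^Nu}\big)\,A^N(q)\,\big(H^s_{u,q}H^u_{q_N,u}\big).
\]
As $N\to\infty$, the points $q_N,u$ tend to $z$, and $\sigma^Nq_N,\sigma^Nu$ tend to $q$. So the first bracket tends to the identity and the second to $H^s_{z,q}$. Symmetrically,
\[
A^N(\sigma^{-N}q_N)=\big(H^u_{q,z}+o(1)\big)\,A^N(q)\,\big(\id+o(1)\big)\quad\text{on }E_I .
\]

By the singular value decomposition there are rotations $R_I$ such that $\psi_IR_I^2$ is symmetric. Its eigenvalues are then real with distinct moduli. By Kronecker's theorem there is a sequence $N\to\infty$ along which $A^N(q)|_{E_I}$, divided by its norm, tends to $R_I$ for all $I$ simultaneously. Along it, $A^{2N}(\sigma^{-N}q_N)|_{E_I}$ tends, up to scalars, to $R_I\psi_IR_I$, which is conjugate to $\psi_IR_I^2$. So $q_N$ has a gap inside each pair $I$ for large $N$ in this sequence. The other gaps come from domination.
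\end{proof}

\subsection{Absence of tangencies}

\begin{proposition}\label{notangency}
Let $\cV\subseteq\cU$ be open, and suppose that every periodic point has a gap at $i$ for every parameter in $\cV$. Then every heteroclinic point is $i$-transverse for every parameter in $\cV$.
\end{proposition}

\begin{proof}
Suppose that $y\in\cH(p,q)$ is not $i$-transverse for some $X\in\cV$. Choose $y'\in\cH(q,p)$ to which (F2) applies, and fix $L'$ close to the identity making $y'$ $i$-transverse. The determinant of the map $G_i(y)\to\R^d/F_i(y)$ induced by $L$ vanishes at $L=\id$. It takes both signs arbitrarily near $\id$: this is clear in $\GL(d,\R)$, and rescaling $L$ by a positive number does not affect the sign. Choose a short path $L_t$, $t\in[0,1]$, with opposite signs at its ends, such that all $X_{L_t,L'}$ lie in $\cV$. Let $A_t$ be the corresponding cocycles.

For $t=0,1$ the set $K=\Or(p)\cup\Or(q)\cup\Or(y)\cup\Or(y')$ has a dominated splitting $G_i\oplus F_i$ for $A_t$, by Lemma \ref{inclination}(3). We orient $G_i$ continuously over $K$ as follows. On the compact set $K\setminus\{\sigma^ny:n\ge1\}$ the bundle $G_i$ does not depend on $t$. This set is totally disconnected, so we can fix one continuous orientation there. On $\{\sigma^ny:n\ge1\}$ the bundle $\R^d/F_i$ does not depend on $t$. Fix an orientation of it that converges to the one induced by $G_i$ over $\Or(q)$, and transfer it to $G_i$ by projection.

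Let $s_t(x)=\pm1$ be the sign of $A_t(x):G_i(x)\to G_i(\sigma x)$. By construction,
\[
s_0=s_1\ \text{ on }K\setminus\{y\},\qquad s_0(y)=-s_1(y).
\]
For $t=0,1$ the splitting and the orientation extend to the maximal invariant set of a small neighborhood of $K$, and $s_t$ is locally constant there.

Form a periodic point $x$ by concatenating one very long central segment of $y$ and one of $y'$. The point $y$ is isolated in $K$, and the orbit of $x$ passes near it exactly once per period. So the product of $s_t$ over this orbit has opposite signs for $t=0$ and $t=1$. This product is the sign of the product of the $i$ eigenvalues of largest modulus of the return matrix of $x$. But $x$ has a gap at $i$ for all $t\in[0,1]$, so that product of eigenvalues is real, nonzero and continuous in $t$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Let $\cV\subseteq\cU$ be open and nonempty. We shrink it finitely many times, keeping it open and nonempty.

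Consider the intervals $I$ in turn. If some parameter in $\cV$ has a pinching $I$-bunched periodic point $p_I$, put $p_I$ in $\cP$ and shrink $\cV$ so that $p_I$ keeps these properties throughout. Otherwise, by Proposition \ref{pinching}, no parameter in $\cV$ has any $I$-bunched periodic point. In that case Proposition \ref{notangency} shows that $I$ is wide throughout $\cV$.

It remains to obtain (R), and (T) for each $p_I$. These are finitely many conditions. By Section \ref{ssec:twist}, each holds on a nonempty open subset of any nonempty open subset of $\cV$. Thus every nonempty open set contains a nonempty open set of weakly typical parameters.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:geo}

\subsection{Coding}\label{ssec:coding}
Let $X_0$ be a $C^2$ vector field generating a transitive Anosov flow. We use the standard symbolic description of $X_0$ and of its perturbations \cite{Bo73,BR,FH}. There are an infinite transitive subshift of finite type $\Sigma$, smooth transverse discs $D_s$ indexed by its symbols, and a $C^2$-neighborhood of $X_0$, such that the following hold for $X$ in that neighborhood.
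\begin{enumerate}
\item There are H\"older maps $x\mapsto\pi_X(x)\in D_{x_0}$ and $r_X:\Sigma\to(0,\infty)$ such that the flow takes $\pi_X(x)$ to $\pi_X(\sigma x)$ in time $r_X(x)$. The resulting semiconjugacy from the suspension is onto and finite-to-one.
\item The sequence $\pi_X(\sigma^nx)$ is the only orbit of the Poincar\'e maps $D_{x_n}\to D_{x_{n+1}}$ of $X$ that stays within a fixed small distance of $\pi_{X_0}(\sigma^nx)$.
\item The maps $\pi_X$, $r_X$ and the Anosov splitting depend continuously on $X$, and have uniform H\"older exponents and constants.
\item The equilibrium state of a H\"older potential is the image of the suspension of the equilibrium state of a H\"older potential on $\Sigma$.
\end{enumerate}
The coding for $X$ comes from that for $X_0$ by structural stability. The uniformity in (3) holds because those exponents and constants are controlled by the hyperbolicity constants and the $C^2$ norm.

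The normal bundle of the flow splits as $N^u\oplus N^s$, where $N^{u}=(E^{u}\oplus\R X)/\R X$ and likewise for $N^s$. On the discs we identify it with their tangent bundle. Trivialize $\pi_X^*N^u$ by projecting, in coordinates on the discs, to a fixed nearby subspace on each sufficiently small cylinder. The derivatives of the Poincar\'e maps then define cocycles $A_X$ on $\Sigma$ with $d=\dim E^u$. They satisfy \eqref{holder} with uniform constants and depend continuously on $X$.

The positive exponents of an equilibrium state of the flow are those of $A_X$ for the measure in (4), divided by the mean of $r_X$. So by Theorems \ref{criterion} and \ref{generic}, it suffices to prove that the family $A_X$ is flexible within the class of flows considered. The bundle $N^s$ and the negative exponents are handled in the same way. Note that an invariant smooth volume is the equilibrium state of a H\"older potential \cite{BR}.

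\subsection{Perturbing the metric}
We use the following observation twice. Let $G$ be a matrix Lie group with Lie algebra $\mathfrak g$. Let $S\mapsto\Xi_t(S)$ be linear isomorphisms from a fixed vector space onto $\mathfrak g$, continuous in $t$. Let $\chi\ge0$ be a bump function of integral one, and let $\Psi(S)\in G$ be the transition matrix, across the support of $\chi$, of
\begin{equation}\label{control}
\dot u=\chi(t)\,\Xi_t(S)\,u .
\end{equation}
Then $D\Psi(0)=\int\chi(t)\,\Xi_t\,dt$, which is invertible if the support of $\chi$ is short. So $\Psi$ is a diffeomorphism from a neighborhood of $0$ onto a neighborhood of the identity.

We view geodesic flows on the bundle of rays in $T^*M$, identified with the level $\{H=\frac12\}$ of the Hamiltonian $H(p)=\frac12|p|_g^2$. The generating vector field $X_H$ is $C^{k-1}$ and depends continuously on $g\in\mathcal G^k$. The flow is Anosov and preserves volume, so it is transitive, and Section \ref{ssec:coding} applies. The normal bundle $\ker dH/\R X_H$ is symplectic, and $N^u,N^s$ are Lagrangian.

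The next lemma is a version, for $1$-jets, of the perturbation theorem of Klingenberg and Takens \cite{KT}. We include a proof because we need continuous families of $C^k$ metrics.

\begin{lemma}\label{metricpert}
Let $g$ be a $C^k$ metric, $c$ an embedded geodesic arc, and $V$ a neighborhood of an interior point of $c$. For symplectic maps $\Psi$ near the identity there are $C^k$ metrics $g_\Psi$, continuous in $\Psi$, with $g_\id=g$ and $g_\Psi=g$ outside $V$. The lift of $c$ remains an orbit segment, and the linearized flow along it on the normal bundle is the original one precomposed with $\Psi$.
\end{lemma}

\begin{proof}
Let $d=\dim M-1$. The arc is $C^{k+1}$, so near the given point there is a $C^{k+1}$ chart $(t,x)\in\R\times\R^d$ in which $c(t)=(t,0)$ has unit speed. Let $p_0,\dots,p_d$ be the dual coordinates. Along the lift of $c$ we have $p_0=1$ and $p_l=g_{0l}(t,0)$. So the $2d$ functions
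\[
\xi_l=x_l\,p_0,\qquad \zeta_l=p_l-g_{0l}(t,0)\,p_0\qquad(1\le l\le d)
\]
vanish on the lift. Their differentials there are independent, and the common kernel is spanned by $X_H$ and the radial direction. The radial direction is transverse to $\ker dH$. Hence these differentials are linear coordinates on the normal bundle.

For a quadratic form $S$ on $\R^{2d}$ put
\[
H_S=H+\chi(t)\,\beta(x)\,S(\xi,\zeta),
\]
where $\beta=1$ near $0$ and $\chi\beta$ is supported in $V$ and in the chart. Since $\xi$ and $\zeta$ are linear in $p$, the function $H_S$ is quadratic in $p$ with $C^k$ coefficients. For small $S$ it is therefore the Hamiltonian of a $C^k$ metric.

The difference $H_S-H$ vanishes, together with its differential, along the lift of $c$. So the lift is still an orbit, with the same normal bundle. Trivialize this bundle by the unperturbed linearized flow. The perturbed one then has the form \eqref{control}, where $\Xi_t(S)$ is the Hamiltonian matrix of the form $S(d\xi,d\zeta)$. This is an isomorphism onto $\mathfrak{sp}(2d,\R)$, and the observation above finishes the proof.
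\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Work in a neighborhood in $\mathcal G^k$ on which the coding is defined. We first verify (F2). Since the coding is finite-to-one, a heteroclinic point $y$ codes a non-closed geodesic $c$, asymptotic at both ends to closed geodesics. Only finitely many orbits of $\Sigma$ code $c$ or its reverse. Let $y'$ be heteroclinic and outside these orbits, and let $c'$ be its geodesic.

A geodesic cannot return to a point with the opposite velocity, and $c$ is not closed. So $c$ is nowhere tangent to another of its own arcs, to $c'$, or to the limiting closed geodesics of $c$ and $c'$. Its intersections with these curves therefore occur at countably many times. Choose a time that is not one of these, strictly between $\pi_X(y)$ and $\pi_X(\sigma y)$. The ends of $c$ and $c'$ converge to the closed geodesics. So a small ball about the chosen point meets all these curves only in one short arc of $c$. Choose a disjoint ball for $c'$ in the same way.

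For $L\in\SL(N^u)$, the map $L\oplus(L^*)^{-1}$ of $N^u\oplus N^s\cong N^u\oplus(N^u)^*$ is symplectic. Use Lemma \ref{metricpert} in the first ball to precompose the linearized flow from $\pi_X(y)$ to $\pi_X(\sigma y)$ with this map. Do the same for $L'$ in the second ball.

All the orbits involved persist, so by item (2) of Section \ref{ssec:coding} the map $\pi_X$ is unchanged on $\overline{\Or(y)}\cup\overline{\Or(y')}$. At these points the old splitting $N^u\oplus N^s$ is still invariant and hyperbolic, so it is also the new one. The trivialization is thus unchanged there, and (F2) holds.

For (F1), a periodic point $q$ codes a closed geodesic, traversed some number $m$ of times. Let $B$ be the linearized flow on $N^u$ over one primitive period. The same perturbation, made at a point where this geodesic does not cross itself, changes the return matrix of $q$ to $(BL)^m$.

So the family is flexible, and every metric in $\mathcal G^k$ has a neighborhood in which the conclusion holds on an open and dense set. The theorem follows.
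\end{proof}

\section{Proof of Theorems \ref{volmain}, \ref{allmain} and \ref{cocmain}}\label{sec:rest}

\subsection{Conservative perturbations}
A single perturbation lemma serves both classes of vector fields.

\begin{lemma}\label{fieldpert}
Let $\dim M\ge3$, let $\omega$ be a smooth volume, and let $X$ be a non-vanishing $C^k$ vector field. Let $c$ be an embedded orbit segment and $V$ a neighborhood of an interior point of $c$. For $\Psi$ near the identity in the special linear group of the normal space, there are divergence-free $C^k$ fields $Y_\Psi$, continuous in $\Psi$, with $Y_\id=0$. They are supported in $V$ and vanish on $c$, and the normal linearized flow of $X+Y_\Psi$ along $c$ is that of $X$ precomposed with $\Psi$.
\end{lemma}

\begin{proof}
Let $n=\dim M-1$. Take a smooth chart $(t,x)\in\R\times\R^n$ in which $\omega$ is Lebesgue measure and the arc is a graph $x=\gamma(t)$. The function $\gamma$ is $C^{k+1}$. After the volume-preserving change $(t,x)\mapsto(t,x-\gamma(t))$, the arc is $\{x=0\}$.

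For a traceless matrix $S$, the $(n-1)$-form $\iota_{Sx}\,dx$ on $\R^n$ is closed. So it has a primitive $\theta_S$ depending linearly on $S$. Define $Z_S$ by $\iota_{Z_S}dx=d(\beta\theta_S)$, where $\beta$ has small support and equals $1$ near $0$. Then $Z_S$ is divergence-free and equals $Sx$ near $0$.

The field $(0,\chi(t)Z_S(x))$ is divergence-free, is $C^k$ in the original coordinates, and vanishes on the arc. Add it to $X$, use $t$ as parameter, and trivialize the normal bundle by the unperturbed flow. The normal linearized flow takes the form \eqref{control}, where $\Xi_t$ is a nonzero multiple of a conjugation of $\mathfrak{sl}(n,\R)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{volmain} and \ref{allmain}]
Volume-preserving Anosov flows are transitive, so Section \ref{ssec:coding} applies to both classes. For Theorem \ref{allmain}, fix any smooth volume $\omega$. Each point of a non-closed orbit that is asymptotic to closed orbits has a neighborhood meeting the closure of that orbit only in a short arc. This neighborhood can be chosen to miss the closure of any other given orbit of this kind. So (F1) and (F2) follow as in the proof of Theorem \ref{main}, using Lemma \ref{fieldpert} with $\Psi=L\oplus\id$ on $N^u\oplus N^s$. For the cocycle on $N^s$ use $\id\oplus L$. Intersecting the two resulting open and dense sets gives both theorems.
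\end{proof}

\subsection{Cocycles}

\begin{proof}[Proof of Theorem \ref{cocmain}]
The constant in \eqref{holder} is locally uniform on $C^\alpha(\Sigma,G)$. A periodic point is isolated in its orbit. Heteroclinic points $y,y'$ on different orbits are isolated in $\overline{\Or(y)}\cup\overline{\Or(y')}$. Multiplying $A$ on the right by $L$ or $L'$ on small cylinders about these points gives (F1) and (F2). Now apply Theorems \ref{generic} and \ref{criterion}.
\end{proof}

\end{document}
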